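\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\Teich{\mathcal T}
\newcommand\ML{\mathcal{ML}}
\newcommand\PML{\mathcal{PML}}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cE{\mathcal E}
\newcommand\cU{\mathcal U}
\newcommand\cW{\mathcal W}
\newcommand\cX{\mathcal X}
\newcommand\mm{\mathbf m}
\newcommand\Z{\mathbb Z}
\newcommand\dist{\operatorname{dist}}
\newcommand\tr{\operatorname{tr}}

\begin{document}

\title[Global topology of deformation spaces]{Global topology of deformation spaces of hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the space $AH(S)$ of Kleinian surface groups of a closed surface $S$ has the shape, or \v Cech homotopy type, of the classifying space of an explicit right-angled Artin group. We also prove that Bers compactifications, and the components of $AH(M)$ for acylindrical $M$, are cellular, and that their boundaries have the shape of spheres.
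\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact, orientable, hyperbolizable 3-manifold with incompressible boundary, and let $AH(M)$ be the space of marked hyperbolic 3-manifolds with the homotopy type of $M$. Its interior is a union of open balls, and the Ending Lamination Theorem lists the points which must be added to obtain the whole space. One would like to know what space results. A good deal has been learned about its local topology, but as far as we know the only homotopy invariant which has been computed is the set of components. In this paper we determine the global topology, up to shape equivalence, in three basic cases: surface groups, Bers slices and acylindrical manifolds.

Shape is the usual substitute for homotopy type when a space is not locally connected. A map $\theta:X\to K$ is a {\em shape equivalence} if, for every absolute neighborhood retract (ANR) $N$, it induces a bijection $[K,N]\to[X,N]$ between sets of homotopy classes; see \cite{MS}. Such a map induces an isomorphism of \v Cech cohomology rings.

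Let $S$ be a closed oriented surface of genus $g\ge2$. Form a graph whose vertex set $V$ consists of all triples
$$v=(\gamma,k,\varepsilon),\qquad k\in\Z\setminus\{0,1\},\quad\varepsilon=\pm1,$$
where $\gamma$ is an isotopy class of essential simple closed curves. Two vertices are adjacent when their curves are distinct and disjoint. Let $K(S)$ be the Salvetti complex of this graph. It has a circle for each vertex and a $j$-torus for each clique of $j$ vertices, and it is a classifying space for the associated right-angled Artin group.

\begin{theorem}\label{main}
If $S$ is a closed oriented surface of genus at least two, then there is a shape equivalence $\theta:AH(S)\to K(S)$.
\end{theorem}

\begin{corollary}\label{cohomology}
The \v Cech cohomology group $\check H^j(AH(S);\Z)$ is a product of copies of $\Z$, one for each clique of $j$ vertices in $V$. It has infinite rank if $1\le j\le3g-3$ and vanishes if $j>3g-3$. In particular, $AH(S)$ is not contractible.
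\end{corollary}

The circles have a simple meaning. Fix $O\in\Teich(S)$ and let $D_\gamma$ be the Dehn twist about $\gamma$. The quasifuchsian groups with conformal boundaries $(D_\gamma^{\varepsilon kn}O,D_\gamma^{\varepsilon(k-1)n}O)$ accumulate, as $n\to\infty$, at a group in which $\gamma$ is parabolic. This is the wrapping construction of Anderson and Canary \cite{AC}. One may follow this sequence out to the boundary and then return by opening the cusp. Theorem \ref{main} says that these circuits are independent, apart from the commutation of those based on disjoint curves, and that they account for the entire shape of $AH(S)$.

The compact deformation spaces behave quite differently. A compact subset of an $n$-manifold is {\em cellular} if it is the intersection of a sequence of closed topological $n$-balls, each contained in the interior of the previous one.

\begin{theorem}\label{cellular}
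Let $X$ be either the closure of a Bers slice of a closed surface, or a component of $AH(M)$, where $M$ is acylindrical and has a non-toroidal boundary component. Let $d$ be the complex dimension of the associated Teichm\"uller space. Then $X$ is cellular, in the space of quadratic differentials or in the character variety respectively, and $\partial X$ has the shape of the sphere $S^{2d-1}$.

In particular, the complement of a Bers compactification in $\mathbb C^{3g-3}$ is homeomorphic to $S^{6g-7}\times\mathbb R$.
\end{theorem}

This is the counterpart for Kleinian groups of the theorem that the connectedness locus of polynomials of a given degree is cellular, due to Douady and Hubbard in degree two, Branner and Hubbard \cite{BrannerHubbard} in degree three and Lavaurs \cite{Lavaurs} in general.

We do not determine singular homotopy groups, and we do not treat manifolds with essential annuli other than $S\times[0,1]$.

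\subsection*{History and prior results}

Bers \cite{Bers} proved that his slices have compact closure, and Thurston \cite{Thurston} proved that $AH(M)$ is compact when $M$ is acylindrical. The points of these spaces are classified by their end invariants \cite{ELC1,ELC2}, but the classification does not describe the topology. Kerckhoff and Thurston \cite{KT} found that the Bers compactification depends on its base point, and Brock \cite{BrockInv} showed that end invariants are discontinuous. Ohshika \cite{OhshikaReduced} removed the dependence on the base point by passing to a non-Hausdorff quotient of the Bers boundary.

Anderson, Canary and McCullough \cite{ACM} determined which components of the interior of $AH(M)$ have intersecting closures. McMullen \cite{McMullen} and Bromberg--Holt \cite{BrombergHolt} used wrapping to produce self-bumping, which was analyzed further by Ito \cite{Ito} and Ohshika \cite{OhshikaBump}. Bromberg \cite{Bromberg} and Magid \cite{Magid} proved that spaces of surface groups are not locally connected. Bromberg conjectured the same for the spaces in Theorem \ref{cellular} (see \cite{Canary}), so one should not expect them to be closed balls. In the positive direction, Brock, Bromberg, Canary and Minsky \cite{BBCM}, and then the same authors with Lecuire \cite{BBCLM}, established local connectivity at minimally parabolic and at quasiconformally rigid points. They build paths in Teichm\"uller space along which certain projection coefficients $\mm_\gamma$ stay under control. We use the same coefficients to control homotopies of all dimensions. Theorem \ref{main} also depends essentially on the convergence criterion of Brock, Bromberg, Canary and Lecuire \cite{BBCL}.

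\subsection*{Sketch of proof}

\subsubsection*{Vanishing laminations}
Compactify Teichm\"uller space to a ball $Z$ by adding the sphere of projective measured laminations. We compare $Z$ with a compact deformation space $X$ by means of a relation: a boundary group is related to every lamination which has length zero in it. The laminations related to a given group form a convex set. The groups related to a given lamination form a deformation space of the same kind as $X$, but of smaller dimension. By induction, all fibers of the relation have the shape of a point, and hence so does $X$. A Morse theory argument on Stein neighborhoods then gives cellularity.

\subsubsection*{Wrapping coordinates}
For each $v\in V$ we construct a circle-valued function $\theta_v$ on $AH(S)$ which measures progress along wrapping sequences of type $v$. Twisting numbers give a discontinuous first approximation. Its jumps are bounded, because the twisting can be recovered from the set of Dehn twists by which a sequence can be re-marked without diverging.

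\subsubsection*{Controlled contractions}
Finally we repeat the induction on the coarse fibers of $\theta=(\theta_v)$. Since $AH(S)$ is not compact, we must prevent our homotopies from pinching the same curve on both sides. We contract along Teichm\"uller geodesics, and truncate the Fenchel--Nielsen coordinates of curves which become shorter than they should.

\section{Background}

\subsection{End invariants and deformation spaces}

Let $\Sigma$ be a closed oriented surface whose components have genus at least two. We call a geodesic lamination $e$ on $\Sigma$ {\em saturated} if it is the support of a measured lamination, possibly zero, and contains the boundary of the subsurface filled by each of its non-closed components. Cut $\Sigma$ along the closed leaves of $e$, and let $\Sigma_e$ be the union of the pieces which contain no leaf. Let $\Teich(\Sigma_e)$ be the space of marked finite area hyperbolic structures on $\Sigma_e$, with the supremum of the Teichm\"uller metrics of the pieces. Let $d(e)$ be its complex dimension, and let $\ML(\Sigma_e)\subset\ML(\Sigma)$ be the space of measured laminations in $\Sigma_e$.

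We write $\lambda\subset e$ if the support of $\lambda$ lies in $e$. For non-zero $\lambda\in\ML(\Sigma_e)$, let $e\vee\lambda$ be the smallest saturated lamination containing $e$ and $\lambda$. Then $d(e\vee\lambda)<d(e)$.

An {\em end invariant} is a pair $\nu=(e,Y)$, with $e$ saturated and $Y\in\Teich(\Sigma_e)$. The set of end invariants is $\cE(\Sigma)$. Closed leaves record rank one cusps, the other components are ending laminations, and $Y$ is the conformal boundary. We consider three deformation spaces $X$, each a closed subset of a complex manifold $\cX$.

\begin{enumerate}
\item[(B)] $X$ is the closure of the Bers slice with bottom conformal boundary $O\in\Teich(S)$. Here $\Sigma=S$, and $\cX\cong\mathbb C^{3g-3}$ is the space of quadratic differentials.
\item[(A)] $M$ is oriented and acylindrical, and $\Sigma\neq\emptyset$ is the union of its non-toroidal boundary components. By \cite{Johannson} and \cite{ACM}, $AH(M)$ is the disjoint union of two closed sets, exchanged by complex conjugation, according as the marking is homotopic to an orientation-preserving or orientation-reversing homeomorphism onto a compact core. Let $X$ be the first. Let $\cX$ be a neighborhood of $X$ in the variety of characters which are parabolic on the boundary tori. If small enough, it is a manifold of dimension $d(\emptyset)$; see \cite[Ch.~8]{Kapovich}.
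\item[(S)] $X=AH(S)$, and $\Sigma=S^+\sqcup S^-$ consists of the top and bottom copies of $S$. Here $\cX$ is the manifold of non-elementary characters. We write $\nu=(\nu^+,\nu^-)$ and $e=(e^+,e^-)$.
\end{enumerate}
In cases (B) and (A) the space $X$ is compact \cite{Bers,Thurston}. Each $\rho\in X$ has an end invariant $\nu(\rho)$, with lamination $e(\rho)$. We set
$$X_e=\{\rho\in X: e\subset e(\rho)\},\qquad\partial X=\{\rho\in X:e(\rho)\ne\emptyset\}.$$
The next statement combines the Ending Lamination Theorem, the realization and density theorems, and quasiconformal deformation theory.

\begin{theorem}[\cite{ELC1,ELC2,OhshikaEL,NamaziSouto}]\label{classification}
The map $\nu:X\to\cE(\Sigma)$ is injective. It is surjective in cases (B) and (A). In case (S), its image consists of the invariants for which $e^+$ and $e^-$ have no common component. For fixed $e$, the point $\rho(e,Y)$ with invariant $(e,Y)$ depends continuously on $Y$.
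\end{theorem}

For $\nu\in\cE(S)$ we write $\beta(\nu)$ for the corresponding point in case (B).

\begin{theorem}[Brock \cite{BrockLength,BrockInv}]\label{length}
The length of weighted curves extends to a continuous function $(\rho,\lambda)\mapsto\ell_\rho(\lambda)$ on $AH(S)\times\ML(S)$. It vanishes exactly when every component of $\lambda$ lies in $e^+(\rho)$ or $e^-(\rho)$.
\end{theorem}

In case (A), the restriction of $\rho$ to a component $S$ of $\Sigma$ has top invariant $\nu(\rho)|_S$. Its bottom invariant is a conformal structure on all of $S$, by acylindricity and the Covering Theorem; see \cite[\S9]{Kent}. So in both compact cases, $\ell_\rho(\lambda)$ is continuous on $X\times\ML(\Sigma)$ and vanishes exactly when $\lambda\subset e(\rho)$. We also have Bers' inequality \cite{Bers}: $\ell_{\rho(e,Y)}(\lambda)\le2\ell_Y(\lambda)$ for $\lambda\in\ML(\Sigma_e)$.

\subsection{Subsurface projections and Kleinian surface groups}

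We use the projections $\pi_W(\nu)$ to the curve complexes of essential subsurfaces $W$, and the distances $d_W$ between them, as in \cite{MM2,ELC1}. We write $d_\gamma$ when $W$ is the annulus about $\gamma$, and we count this annulus among the subsurfaces with $\gamma\subset\partial W$. If $\nu=(e,Y)$, $b\in\Teich(S)$ and $\gamma$ is not a leaf of $e$, let
$$\mm_\gamma(\nu,b)=\max\Big\{1,\ \frac1{\ell_Y(\gamma)},\ \sup_{\gamma\subset\partial W}d_W(\nu,b)\Big\},$$
where $1/\ell_Y(\gamma)=0$ if $\gamma$ does not lie in $S_e$. Define $\mm'_\gamma$ in the same way, omitting the annulus. Both are infinite if $\gamma$ is a leaf of $e$. Otherwise, let $t_\gamma(\nu,b)\in\Z$ be the signed twisting about $\gamma$. Thus $|t_\gamma|=d_\gamma+O(1)$ and $t_\gamma(D_\gamma^j\nu,b)=t_\gamma(\nu,b)+j+O(1)$. If $b$ is omitted, it is the fixed base point $O$. A {\em uniform} constant depends only on $S$ and $O$.

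We need the following standard facts \cite{MM2,Behrstock}.
\begin{enumerate}[(P1)]
\item Suppose that $\gamma\subset\partial W$ is not a leaf of $e$. Then $\pi_W(e,Y)$ is uniformly close to the projection of a shortest marking of $Y$ if $W\subset S_e$, and to the projection of $e$ otherwise. Disjoint laminations have uniformly close projections when both are defined.
\item If $d_\gamma(\nu,\nu')$ is large enough, every geodesic from $\pi_S(\nu)$ to $\pi_S(\nu')$ passes within distance one of $\gamma$.
\item If $\gamma$ crosses $\partial W$, then $\min\{d_\gamma(\nu,\partial W),d_W(\nu,\gamma)\}$ is uniformly bounded.
\item For a fixed curve $\delta$ we have $\sup_Wd_W(\delta,O)<\infty$. Hence, if $\phi$ ranges over products of powers of twists about the components of a fixed multicurve, $d_W(O,\phi O)$ is bounded independently of $\phi$ and $W$, unless $W$ is the annulus about one of these components.
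\end{enumerate}

The first result below is a consequence of the Length Bound Theorem of \cite{ELC2}. Both are recalled in \cite[\S2]{BBCLM}.

\begin{theorem}\label{lengthbound}
For any curves $\gamma_n$ and any $\nu_n\in\cE(S)$, we have $\ell_{\beta(\nu_n)}(\gamma_n)\to0$ if and only if $\mm_{\gamma_n}(\nu_n)\to\infty$.
\end{theorem}

\begin{theorem}[\cite{pullout}]\label{pullout}
Let $\rho_n\to\rho$ in $AH(S)$, and let $\lambda$ be a minimal non-closed lamination filling a subsurface $W$. Then $\lambda\subset e^\pm(\rho)$ if and only if $\pi_W(\nu^\pm(\rho_n))\to\lambda$.
\end{theorem}

Throughout, a sequence in $[0,\infty]$ is called bounded if its upper limit is finite. A sequence $\rho_n\in AH(S)$ with invariants $\nu_n^\pm$ {\em bounds projections} if
\begin{enumerate}[(a)]
\item the geodesics from $\pi_S(\nu_n^+)$ to $\pi_S(\nu_n^-)$ all meet a fixed bounded set, and
\item each curve $\gamma$ satisfies at least one of the following:
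\begin{enumerate}[(i)]
\item one of the sequences $\mm_\gamma(\nu_n^+)$, $\mm_\gamma(\nu_n^-)$ is bounded;
\item both sequences $\mm'_\gamma(\nu_n^\pm)$ are bounded, the numbers $s_n=t_\gamma(\nu_n^+)-t_\gamma(\nu_n^-)$ satisfy $|s_n|\to\infty$, and $t_\gamma(\nu_n^+)=ws_n+O(1)$ for some integer $w$.
\end{enumerate}
\end{enumerate}

\begin{theorem}[{\cite[Thms.~1.1 and 1.2]{BBCL}}]\label{convergence}
A sequence in $AH(S)$ has a convergent subsequence if and only if it has a subsequence which bounds projections. If $\rho_n\to\rho$ bounds projections, then $\rho(\gamma)$ is parabolic if and only if one of the sequences $\mm_\gamma(\nu_n^\pm)$ is unbounded. In that case $\gamma\subset e^\pm(\rho)$ if and only if $\mm_\gamma(\nu_n^\pm)-\mm_\gamma(\nu_n^\mp)\to+\infty$.
\end{theorem}

In particular, a curve satisfying (ii) lies in $e^+(\rho)$ if $w\ge1$ and in $e^-(\rho)$ if $w\le0$.

\subsection{Teichm\"uller geometry}

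The following statements hold in the Teichm\"uller space of any surface of finite type.

\begin{theorem}[Masur--Minsky, Rafi]\label{rafi}\
\begin{enumerate}
\item The projection of a Teichm\"uller geodesic to a non-annular subsurface is a uniform unparametrized quasigeodesic \cite{MM1}, \cite[Thm.~B]{RafiHyp}.
\item Along a Teichm\"uller geodesic, $t_\gamma(Y)$ differs from a monotone function of time by at most a uniform multiple of $1+1/\ell_Y(\gamma)$ \cite[Thm.~1.3 and \S4]{RafiModel}.
\item If all the distances $d_W(Y,Y')$ are at most $c$, and each curve shorter than $\epsilon$ on either surface has the same length on both, then the distance from $Y$ to $Y'$ is bounded in terms of $c$ and $\epsilon$.
\item Moving a bounded distance changes non-annular projections by a bounded amount, and each $\mm_\gamma$ by a bounded factor.
\end{enumerate}
\end{theorem}

Parts (3) and (4) follow from the distance formula \cite[Thm.~6.1]{RafiModel}. We normalize Fenchel--Nielsen twist parameters so that a Dehn twist adds one. With a suitable origin, the twist parameter of a pants curve $\gamma$ then agrees with $t_\gamma(\cdot,b)$ up to a uniform error \cite[Lem.~3.5]{MinskyProduct}.

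\section{Vanishing laminations and cell-like sets}\label{relation}

In this section we show that the compact deformation spaces have the shape of a point. We begin with two topological lemmas. They are variants of classical approximation results for cell-like maps and relations; compare Lacher \cite{Lacher} and Ancel \cite{Ancel}.

Let $A\subset A'$ be non-empty compact subsets of a metric ANR $N$. We say that $A$ is {\em inessential in} $A'$ if it is null-homotopic in every open set $U\supset A'$. Some neighborhood of $A$ is then also null-homotopic in $U$. A set which is inessential in itself is {\em cell-like}.

Let $\Xi$ be a locally compact separable metric space. A {\em carrier} over $\Xi$ is a set $F\subset\Xi\times N$, with non-empty fibers $F(\xi)\subset N$, whose part over each compact subset of $\Xi$ is compact. A {\em chain} is a sequence of carriers $F_0\subset F_1\subset\cdots$ such that $F_i(\xi)$ is inessential in $F_{i+1}(\xi)$ for all $i$ and $\xi$.

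\begin{lemma}\label{carrier}
Let $F_0\subset\dots\subset F_{n+1}$ be a chain over $\Xi$, where $\dim\Xi\le n$, and let $\cU$ be a neighborhood of $F_{n+1}$. There is a neighborhood $\cU_0$ of $F_0$ such that every map to $N$ from a closed, possibly empty, subset of $\Xi$, with graph in $\cU_0$, extends to a map $\Xi\to N$ with graph in $\cU$.
\end{lemma}

\begin{proof}
Let $\cU_{n+1}$ be the interior of $\cU$, and suppose that an open set $\cU_{i+1}\supset F_{i+1}$ has been chosen. For each $\xi$ there are a compact neighborhood $J$ of $\xi$ and open sets $U'\subset U$ in $N$ such that $J\times U\subset\cU_{i+1}$, the set $U'$ contains all fibers of $F_i$ over $J$, and $U'$ is null-homotopic in $U$. Choose a locally finite family of such triples for which the interiors of the sets $J$ cover $\Xi$. Remove the sets $J\times(N\setminus U')$ from $\cU_{i+1}$ to obtain an open set $\cU_i\supset F_i$.

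By Ostrand's theorem \cite{Ostrand}, we may write $\Xi=\Xi_0\cup\dots\cup\Xi_n$, where $\Xi_i$ is the union of a discrete family of closed sets, each lying in one of the sets $J$ used to define $\cU_i$. Suppose that the map has been extended over $\Xi_0\cup\dots\cup\Xi_{i-1}$, with graph in $\cU_i$. On a member of the $i$th family it is defined on a closed subset and takes values in the corresponding $U'$. It is therefore null-homotopic in $U$, and by the homotopy extension theorem it extends over that member with values in $U$. The extended map has graph in $\cU_{i+1}$.
\end{proof}

\begin{lemma}\label{transfer}
Let $A$ be a compact subset of a manifold $U$, let $Z$ be a closed ball, and let $R\subset A\times Z$ be a carrier over $A$ with contractible fibers. If the projection $R\to U$ is null-homotopic, then so is the inclusion $A\to U$.
\end{lemma}

\begin{proof}
Since $U$ is an ANR, the projection $A\times Z\to U$ is null-homotopic on a neighborhood of $R$. By Lemma \ref{carrier}, applied to the constant chain $R$, this neighborhood contains the graph of a map $A\to Z$.
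\end{proof}

We now define the relation, in all three cases. Let $e$ be saturated, with $d(e)>0$ and $X_e\ne\emptyset$, and choose $b_e\in\Teich(\Sigma_e)$. Define
$$\Phi_e:\ML(\Sigma_e)\to\Teich(\Sigma_e)$$
on each component of $\Sigma_e$ as follows. If $\lambda$ has extremal length $a^2$ at $b_e$, travel a distance $a$ from $b_e$ along the Teichm\"uller ray which contracts $\lambda$. This is a homeomorphism, by the theorems of Teichm\"uller and Hubbard--Masur \cite{HubbardMasur}. At the endpoint, $\lambda$ has extremal length $a^2\exp(-2a)\le1$. Hence there is a constant $c$, depending only on $\Sigma$, with
\begin{equation}\label{short}
\ell_{\Phi_e(\lambda)}(\lambda)\le c\qquad\text{for all }\lambda\in\ML(\Sigma_e).
\end{equation}

Let $Z_e=\ML(\Sigma_e)\cup\PML(\Sigma_e)$ be the radial compactification. We identify it with the closed unit ball of $\mathbb R^{2d(e)}$, taking rays to radii, and write $z\mapsto tz$ for the radial contraction. Define
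\begin{align*}
R_e={}&\{(\rho(e,\Phi_e(z)),z):z\in\ML(\Sigma_e)\}\\
&\cup\{(\rho,z)\in X_e\times\PML(\Sigma_e):z\subset e(\rho)\}.
\end{align*}
The fiber of $R_e$ over $\rho\in X_e$ is a point if $e(\rho)=e$. Otherwise it is the projectivized convex cone of transverse measures on $e(\rho)\setminus e$. In either case it is non-empty and contractible. The fiber over $z\in Z_e$ is a point if $z\in\ML(\Sigma_e)$, and is $X_{e\vee z}$ otherwise.

Call a sequence $\lambda_n\in\ML(\Sigma)$ {\em null} for the invariants $(e_n,Y_n)$ if each $\lambda_n$ lies either in $e_n$ or in $\ML(\Sigma_{e_n})$, and $\ell_{Y_n}(\lambda_n)\to0$, this length being zero in the first case. By \eqref{short}, if $(\rho_n,z_n)\in R_e$ and $z_n\to z\in\PML(\Sigma_e)$, then suitable representatives or rescalings of the $z_n$ converge to a representative of $z$ and are null for $\nu(\rho_n)$.

\begin{proposition}\label{celllike}
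In cases (B) and (A), each $R_e$ is compact, and each $X_e$ is compact and cell-like.
\end{proposition}

\begin{proof}
Suppose that $\rho_n\to\rho$, and that $\lambda_n\to\lambda$ is null for $\nu(\rho_n)$. Bers' inequality and Theorem \ref{length} give $\ell_\rho(\lambda)=0$, so $\lambda\subset e(\rho)$. Together with the continuity in Theorem \ref{classification}, this shows that $X_e$ and $R_e$ are closed, and so compact.

We argue by induction on $d(e)$. If $d(e)=0$, then $X_e$ is a point. If $d(e)>0$, the fibers of $R_e$ over $Z_e$ are cell-like by induction. Consider the carrier over $R_e\times[0,1]$ whose fiber at $(\rho,z,t)$ is the fiber of $R_e$ over $tz$. It contains $\rho$ when $t=1$ and $\rho(e,b_e)$ when $t=0$. By Lemma \ref{carrier}, the projection $R_e\to X_e$ is null-homotopic in every neighborhood of $X_e$ in $\cX$. Lemma \ref{transfer} completes the proof.
\end{proof}

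\section{Wrapping coordinates}

In this section and the next, $X=AH(S)$ and $K=K(S)$. We fix a proper metric $\dist$ on $X$. Our goal here is to construct the map $\theta$.

We say that $\nu_n\in\cE(S)$ {\em degenerates along} $\lambda\in\ML(S)$ if $\mm_\gamma(\nu_n)\to\infty$ for each closed leaf $\gamma$ of $\lambda$, and $\pi_W(\nu_n)\to\lambda_0$ for each other component $\lambda_0$, where $W$ is the subsurface it fills. On $S^+\sqcup S^-$ we apply this definition to each side.

\begin{lemma}\label{degenerate}
If $\lambda_n\to\lambda$ and $\ell_{\beta(\nu_n)}(\lambda_n)\to0$, then $\nu_n$ degenerates along $\lambda$. This holds in particular if $\lambda_n\to\lambda$ is null for $\nu_n$.
\end{lemma}

\begin{proof}
Every subsequence has a further subsequence along which $\beta(\nu_n)$ converges. By Theorem \ref{length}, the top invariant of the limit contains $\lambda$. Now apply Theorems \ref{lengthbound} and \ref{pullout}. The last assertion follows from Bers' inequality.
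\end{proof}

\begin{lemma}\label{crossing}
If a curve $\gamma$ satisfies (ii) for a sequence in $X$, then (a) holds and every curve crossing $\gamma$ satisfies (i).
\end{lemma}

\begin{proof}
Since $d_\gamma(\nu_n^+,\nu_n^-)\to\infty$, condition (a) follows from (P2). One of the sequences $|t_\gamma(\nu_n^\pm)|$ tends to infinity, say the top one. If $\delta$ crosses $\gamma$, then $d_\gamma(\nu_n^+,\delta)\to\infty$. So for large $n$, the curve $\delta$ is neither short nor a leaf in $\nu_n^+$, and (P3) bounds $d_W(\nu_n^+,\gamma)$ for all $W$ with $\delta\subset\partial W$. By (P4), $\mm_\delta(\nu_n^+)$ is bounded.
\end{proof}

Let $v=(\gamma,k,\varepsilon)\in V$. If $\rho(\gamma)$ is not parabolic, put $t^\pm=t_\gamma(\nu^\pm(\rho))$ and $s=t^+-t^-$. Define
$$u_v(\rho)=|s|\qquad\text{if $s$ has sign $\varepsilon$ and }|t^+-ks|<|s|/2,$$
and $u_v(\rho)=0$ in all other cases. Since $k\ne0,1$, we have $u_v\le2\min\{|t^+|,|t^-|\}$. Thus $u_v(\rho_n)$ is bounded whenever $\gamma$ satisfies (i). If $\rho_n$ bounds projections, then $u_v(\rho_n)\to\infty$ exactly when $\gamma$ satisfies (ii) with $w=k$ and $\varepsilon s_n\to+\infty$. In that case $u_v(\rho_n)=|s_n|$ for large $n$.

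\begin{lemma}\label{finite}
Only finitely many of the functions $u_v$ are unbounded on a given compact subset of $X$.
\end{lemma}

\begin{proof}
Otherwise there are distinct $v_n=(\gamma_n,k_n,\varepsilon_n)$ and a convergent sequence $\rho_n$ which bounds projections, with $u_{v_n}(\rho_n)\to\infty$. After passing to a subsequence, the $\gamma_n$ are all equal or all distinct. If they are equal, then $|k_n|\to\infty$, and the curve satisfies neither (i) nor (ii).

Suppose that they are distinct, and pass to a subsequence with $\gamma_n/\ell_O(\gamma_n)\to\lambda$. Both $|t_{\gamma_n}(\nu_n^\pm)|$ tend to infinity. By Theorem \ref{lengthbound} and Lemma \ref{degenerate}, both $\nu_n^+$ and $\nu_n^-$ degenerate along $\lambda$. The two invariants of $\lim\rho_n$ have no common component, so by Theorem \ref{pullout} all leaves of $\lambda$ are closed. Let $\delta$ be one of them. It fails (i), so it satisfies (ii), and $d_\delta(\nu_n^+,\nu_n^-)\to\infty$.

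For large $n$ the curve $\gamma_n$ enters the collar of $\delta$, and so crosses $\delta$. By (P4), $d_{\gamma_n}(\nu_n^\pm,\delta)\to\infty$. Then (P3) bounds both $d_\delta(\nu_n^\pm,\gamma_n)$, which is a contradiction.
\end{proof}

The next lemma bounds the jumps of $u_v$. We let $D=D_\gamma$ act on $X$ by change of marking, so that $\nu^\pm(D\rho)=D\nu^\pm(\rho)$.

\begin{lemma}\label{stable}
Let $\rho_n$ and $\hat\rho_n$ be sequences in a compact subset of $X$. Suppose that $u_v(\rho_n)\to\infty$ and that
$$\max\{\dist(D^j\rho_n,D^j\hat\rho_n):|j|\le u_v(\rho_n)^2\}\to0.$$
Then $|u_v(\hat\rho_n)-u_v(\rho_n)|$ is bounded.
\end{lemma}

\begin{proof}
We may pass to subsequences freely, so we assume that every convergent sequence which appears bounds projections, and that $\rho_n$ and $\hat\rho_n$ converge. We write $t_n^\pm,s_n$ and $\hat t_n^\pm,\hat s_n$ for their twisting numbers about $\gamma$.

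We use the following observation. Suppose that a sequence bounds projections, that both of its coefficients $\mm'_\gamma$ are bounded, and that $|s_n|\to\infty$. Then its re-marking by $D^{-j_n}$ has a convergent subsequence if and only if, along a subsequence,
\begin{equation}\label{progression}
t_n^+-j_n=ws_n+O(1)\qquad\text{for some }w\in\Z.
\end{equation}
Indeed, by (P4), re-marking changes $\mm'_\gamma$, and all coefficients of the other curves disjoint from $\gamma$, by bounded amounts. If \eqref{progression} holds, then $\gamma$ satisfies (ii) after re-marking, and Lemma \ref{crossing} supplies the remaining conditions for Theorem \ref{convergence}. Conversely, (ii) for the re-marked sequence is \eqref{progression}, and (i) gives \eqref{progression} with $w=0$ or $1$.

For $\rho_n$ we have $t_n^+=ks_n+O(1)$. So we may assume that $D^{-ks_n}\rho_n$ converges to a group with $\gamma\subset e^-$, and that $D^{-(k-1)s_n}\rho_n$ converges to a group with $\gamma\subset e^+$. By hypothesis, the same re-markings of $\hat\rho_n$ have the same limits. Apply Theorem \ref{convergence} to them. The first shows that $\mm'_\gamma(\nu^+(\hat\rho_n))$ is bounded, and the second that $\mm'_\gamma(\nu^-(\hat\rho_n))$ is bounded. They also give integers $w\le0$ and $w'\ge1$ with
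$$\hat t_n^+-ks_n=w\hat s_n+O(1),\qquad\hat t_n^+-(k-1)s_n=w'\hat s_n+O(1).$$
Hence $s_n=(w'-w)\hat s_n+O(1)$, and $|\hat s_n|\to\infty$.

Now take $j_n=ks_n+\hat s_n$. By the observation, $D^{-j_n}\hat\rho_n$ has a convergent subsequence, and therefore so does $D^{-j_n}\rho_n$. By the observation again, $\hat s_n$ is an integer multiple of $s_n$ up to bounded error. This forces $w'-w=1$, so $w=0$. Thus $\hat s_n=s_n+O(1)$ and $\hat t_n^+=k\hat s_n+O(1)$, as required.
\end{proof}

We regard a point of $K$ as a function $x:V\to[0,\infty)$ whose support is a clique, and we topologize each coordinate as the circle $[0,\infty]/(0\sim\infty)$. We give $K$ its metric topology as a cube complex, in which it is an ANR. Expressions such as $|x(v)-x'(v)|$ always refer to the values in $[0,\infty)$, and $\|x-x'\|$ is their maximum over $v$.

\begin{proposition}\label{theta}
There is a continuous map $\theta=(\theta_v):X\to K$ which takes compact sets into finite subcomplexes, such that each $|\theta_v-u_v|$ is bounded on compact sets.
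\end{proposition}

\begin{proof}
Let $\cW_v$ be the closed set of points near which $u_v$ is unbounded. By Theorem \ref{convergence}, $\gamma$ is parabolic on $\cW_v$, so $u_v$ vanishes there. By Lemma \ref{finite}, the family $\{\cW_v\}$ is locally finite.

We claim that, for $\rho$ in a compact set, the finite cluster values of $u_v$ at $\rho$ lie within a bounded distance of $u_v(\rho)$. If not, there are points $\rho_n$ in that set with finite cluster values $a_n$ such that $|a_n-u_v(\rho_n)|\to\infty$. As $u_v$ takes integer values, there are points $\hat\rho_n$ arbitrarily close to $\rho_n$ with $u_v(\hat\rho_n)=a_n$. Choose them so that $\dist(D^j\rho_n,D^j\hat\rho_n)<1/n$ for $|j|\le\max\{a_n,u_v(\rho_n)\}^2$. After passing to a subsequence, and exchanging the two sequences if necessary, this contradicts Lemma \ref{stable}.

A partition of unity now gives a continuous function $\tilde u_v\ge0$ on $X\setminus\cW_v$ such that, after extending by zero, $|\tilde u_v-u_v|$ is bounded on compact subsets of $X$. This property survives multiplication by a cutoff function equal to one near $\cW_v$. So we may assume that the supports of the $\tilde u_v$ are locally finite.

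The finite cluster values of $\tilde u_v$ at points of $\cW_v$ are locally bounded. If $v$ and $v'$ are distinct and not adjacent, then $\min\{\tilde u_v,\tilde u_{v'}\}$ is also locally bounded. Indeed $u_vu_{v'}=0$ if their curves agree, and Theorem \ref{convergence} and Lemma \ref{crossing} apply if their curves cross. Choose a positive continuous function $\kappa$ on $X$ which exceeds all these quantities, and set
$$\theta_v=\max\{0,\tilde u_v-\kappa\}.$$
The support of $\theta(\rho)$ is a clique. At a point of $\cW_v$, the only cluster values of $\theta_v$ are $0$ and $\infty$, so $\theta_v$ is continuous as a map to the circle.
\end{proof}

\section{Controlled contractions}

In this section we show that the coarse fibers of $\theta$ can be contracted within larger coarse fibers.

Call $\cA\subset K\times X$ {\em controlled} if it lies in the product of a finite subcomplex and a compact set, and $\|\theta(\rho)-x\|$ is bounded for $(x,\rho)\in\cA$. We write $\cA(x)\subset X$ for its fiber over $x$. Finite unions of controlled sets are controlled. The closure of a controlled set is compact and controlled, since along a sequence in $\cA$ the coordinate $x(v)$ tends to $\infty$ exactly when $\theta_v(\rho)$ does.

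For $x\in K$ define $b(x)=(b^+(x),b^-(x))\in\Teich(\Sigma)$ by
$$b^+(x)=\Big(\prod_vD_\gamma^{\varepsilon k\lfloor x(v)\rfloor}\Big)O,\qquad b^-(x)=\Big(\prod_vD_\gamma^{\varepsilon(k-1)\lfloor x(v)\rfloor}\Big)O,$$
where $v=(\gamma,k,\varepsilon)$ runs over the support of $x$. Suppose that $x_n$ is a sequence in a finite subcomplex, each of whose coordinates is bounded or tends to $\infty$. We call $\gamma$ {\em active} if $x_n(v)\to\infty$ for some $v=(\gamma,k,\varepsilon)$.

\begin{lemma}\label{criterion}
Suppose that $\cA\subset K\times X$ projects into a finite subcomplex. Then $\cA$ is controlled if and only if every sequence $(x_n,\rho_n)$ in $\cA$ has a subsequence for which each coordinate of $x_n$ is bounded or tends to $\infty$, condition (a) holds, and
\begin{enumerate}
\item both sequences $\mm_\gamma(\nu^\pm(\rho_n),b^\pm(x_n))$ are bounded if $\gamma$ is active,
\item at least one of them is bounded if $\gamma$ is not active.
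\end{enumerate}
\end{lemma}

\begin{proof}
By (P4), condition (2) for $\gamma$ is equivalent to (i). Similarly, if $x_n(v)\to\infty$, then condition (1) for its curve is equivalent to (ii) with $w=k$ and $s_n=\varepsilon x_n(v)+O(1)$.

A sequence satisfying the stated conditions therefore bounds projections, and $|u_v(\rho_n)-x_n(v)|$ is bounded for each $v$. By Theorem \ref{convergence} and Proposition \ref{theta}, it has a subsequence along which $\rho_n$ converges and $\|\theta(\rho_n)-x_n\|$ is bounded. If every sequence in $\cA$ has such a subsequence, then $\cA$ is controlled.

Conversely, let $\cA$ be controlled. Pass to a subsequence which bounds projections, and for which each coordinate of $x_n$ is bounded or tends to $\infty$. Each $|u_v(\rho_n)-x_n(v)|$ is bounded, which gives (1). A curve failing (i) satisfies (ii) with $w\ne0,1$. Some $u_v$ based on that curve is then unbounded, so the curve is active. This gives (2).
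\end{proof}

\begin{corollary}\label{limits}
Let $\cA$ be controlled, let $(x_n,\rho_n)\in\cA$, and suppose that $\rho_n\to\rho$.
\begin{enumerate}
\item If $\mm_\gamma(\nu^\pm(\rho_n),b^\pm(x_n))\to\infty$, then $\gamma\subset e^\pm(\rho)$.
\item If $x_n$ is constant and $\nu(\rho_n)$ degenerates along $\lambda\in\ML(\Sigma)$, then $\lambda\subset e(\rho)$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), pass to a subsequence as in Lemma \ref{criterion}. Then $\gamma$ is not active and its coefficient on the other side is bounded, so Theorem \ref{convergence} applies. Part (2) follows from (1) and Theorem \ref{pullout}.
\end{proof}

From now on we consider curves on $\Sigma=S^+\sqcup S^-$, and compute their coefficients on the side which contains them. Given $b=b(x)$ and a saturated $e$, project a shortest marking of $b$ to a marking of $\Sigma_e$ (see \cite{Behrstock}), and choose $b_e\in\Teich(\Sigma_e)$ on which this marking has uniformly bounded length. Then $b_e$ is uniformly thick, and $d_W(b_e,b)$ is uniformly bounded for all essential $W\subset\Sigma_e$ other than peripheral annuli. We use this base point to define $\Phi_e$ and $R_e$.

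\begin{lemma}\label{backtrack}
There is a uniform constant $c$ with the following property. Let $(\rho,z)\in R_e$ and $t\in[0,1]$, with $tz\in\ML(\Sigma_e)$. Put $\nu=\nu(\rho)$, $Y=\Phi_e(tz)$ and $\hat\nu=(e,Y)$.
\begin{enumerate}
\item If $\gamma\subset\partial W$ and $\gamma$ is not a leaf of $e(\rho)$, then
$$d_W(\hat\nu,b)\le\begin{cases}c\,\mm_\gamma(\nu,b)&\text{if $W$ is not an annulus,}\\ c\,\mm_\gamma(\nu,b)+c/\ell_Y(\gamma)&\text{if $W$ is an annulus.}\end{cases}$$
\item $\pi_S(\hat\nu^\pm)$ equals $\pi_S(\nu^\pm)$ or lies within $c$ of a geodesic from $\pi_S(b^\pm)$ to $\pi_S(\nu^\pm)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $W$ does not lie in $\Sigma_e$, both $\pi_W(\nu)$ and $\pi_W(\hat\nu)$ are close to $\pi_W(e)$. Otherwise we work in the component of $\Sigma_e$ containing $W$. If $z\in\ML(\Sigma_e)$, then $Y$ lies on the segment from $b_e$ to the conformal structure in $\nu$, and Theorem \ref{rafi}(1),(2) gives the estimate. If $z\in\PML(\Sigma_e)$, then either $Y=b_e$ on this component, or $Y$ lies on the ray contracting some $\lambda\subset e(\rho)$.

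We claim that, on the ray contracting any measured lamination $\lambda'$ which crosses $\gamma$, the estimate holds with $1+d_W(\lambda',b)$ in place of $\mm_\gamma(\nu,b)$. If $\lambda'$ is a weighted curve, it is very short far out on the ray. There $\gamma$ is long and the projection to $W$ is close to $\pi_W(\lambda')$, so the claim follows from the estimate for segments. In general, approximate $\lambda'$ by weighted curves. They eventually follow a leaf which crosses $\gamma$ for a long distance, so their projections to $W$ are uniformly close to that of $\lambda'$. The claim follows from the continuity of $\Phi_e$ and Theorem \ref{rafi}(4).

If $\lambda$ crosses $\gamma$, we are done. If not, $\gamma$ is a non-peripheral curve in $\Sigma_{e'}$, where $e'=e\vee\lambda\subset e(\rho)$. Let $\delta$ be a curve which crosses $\gamma$ in the marking defining $b_{e'}$. Then $\pi_W(\delta)$ is uniformly close to $\pi_W(b)$ if $W\subset\Sigma_{e'}$. Otherwise it is close to $\pi_W(e')$, and so to $\pi_W(\nu)$. Apply the claim to $\lambda'=\lambda+\delta/j$ and let $j\to\infty$.

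(2) If $e^\pm\ne\emptyset$, the two invariants share a component. Otherwise Theorem \ref{rafi}(1) applies, directly in the case of a segment. For a ray contracting $\lambda\subset e^\pm(\rho)$ we must locate the end of its projection. If $\lambda$ fills $S$, the projection converges to $\lambda=\pi_S(\nu^\pm)$, by Lemma \ref{degenerate}. If not, $e^\pm(\rho)$ has a closed leaf, which has zero intersection number with $\lambda$. Its flat length tends to zero along the ray, so the projection of the ray is eventually uniformly close to it \cite[\S5]{MM1}.
\end{proof}

The lemma gives no lower bound on $\ell_Y(\gamma)$. None should be expected, since Rafi \cite{RafiShort} found curves which become short along a Teichm\"uller geodesic although they are not short in the corresponding 3-manifold. This is the reason for the truncation in the following proof.

\begin{proposition}\label{contract}
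Every compact controlled set $\cA$ lies in a compact controlled set $\cA'$ such that each non-empty fiber $\cA(x)$ is inessential in $\cA'(x)$, as subsets of $\cX$.
\end{proposition}

\begin{proof}
We show by induction on $d$ that $\cA'$ can be chosen so that $\cA(x)\cap X_e$ is empty or inessential in $\cA'(x)\cap X_e$, for all $x$ and all $e$ with $d(e)\le d$. The proposition is the case $e=\emptyset$. These intersections are compact, by Lemma \ref{degenerate} and Corollary \ref{limits}(2). When $d=0$ they have at most one point, and we take $\cA'=\cA$.

Let $d>0$. Consider $x$ and $e$ with $d(e)=d$ and $A=\cA(x)\cap X_e\ne\emptyset$, and put $b=b(x)$. Let $R$ be the part of $R_e$ over $A$. It is compact, again by Lemma \ref{degenerate} and Corollary \ref{limits}(2). Let $\Xi=R\times[0,1]$. Its dimension is at most a number $n_0$ depending only on $S$. Call $\xi=(\rho,z,t)\in\Xi$ {\em ideal} if $t=1$ and $z\in\PML(\Sigma_e)$. For all other $\xi$, put $Y(\xi)=\Phi_e(tz)$.

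\medskip\noindent{\em Step 1: Truncation.}
For each curve $\gamma$ on $\Sigma$, define $L_\gamma=L_\gamma(x,\cdot):\cA(x)\to[1,\infty]$ by
$$\frac1{L_\gamma(x,\rho)}=\inf_{\rho'\in\cA(x)}\Big(\frac1{\mm_\gamma(\nu(\rho'),b)}+\dist(\rho,\rho')\Big).$$
This function is continuous in $\rho$, and $L_\gamma(x,\rho)\ge\mm_\gamma(\nu(\rho),b)$.

Fix a Bers constant which is valid for all the surfaces $\Sigma_e$. Call a pants decomposition {\em short} on $Y$ if the lengths of its curves are at most this constant. Choose a uniform $\epsilon>0$, smaller than this constant and than the systole of every $b_e$, such that a curve of length at most $\epsilon$ belongs to every short pants decomposition. For each pants decomposition $P$ of $\Sigma_e$, fix Fenchel--Nielsen coordinates $(\ell_\gamma,\tau_\gamma)_{\gamma\in P}$ with $\tau_\gamma=t_\gamma(\cdot,b)+O(1)$.

Let $\xi=(\rho,z,t)$ be non-ideal, and let $P$ be short on $Y(\xi)$. Put $\Lambda_\gamma=c_1L_\gamma(x,\rho)$. Define $Y_P(\xi)$ from $Y(\xi)$ by replacing each $\ell_\gamma$ by $\max\{\ell_\gamma,1/\Lambda_\gamma\}$, and each $\tau_\gamma$ by the nearest point of $[-\Lambda_\gamma,\Lambda_\gamma]$. By Lemma \ref{backtrack}(1), we may choose a uniform $c_1\ge2/\epsilon$ so that only the coordinates of curves shorter than $\epsilon$ are changed. We also take $c_1$ so large that nothing is changed when $(e,Y(\xi))=\nu(\rho)$.

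Since $P$ is short on both $Y(\xi)$ and $Y_P(\xi)$, their projections are uniformly close, except in the annuli whose twists were truncated. Together with Lemma \ref{backtrack}(1), this gives a uniform $c_2$ such that, for every curve $\gamma$,
\begin{equation}\label{truncated}
\min\{\mm_\gamma((e,Y(\xi)),b),L_\gamma\}-c_2\le\mm_\gamma((e,Y_P(\xi)),b)\le c_2L_\gamma.
\end{equation}
Two choices of $P$ give the same truncated lengths, and the same truncated twisting up to a uniform error. By Theorem \ref{rafi}(3), the finite set
$$H(\xi)=\{Y_P(\xi):P\text{ is short on }Y(\xi)\}$$
has diameter less than a uniform constant $r$. Shortness is a closed condition, locally only finitely many $P$ occur, and each $Y_P$ is continuous. Hence $H$ is a carrier over the non-ideal part of $\Xi$.

For non-ideal $\xi$ and $0\le i\le n_0+1$, let $F_i(\xi)$ be the set of all $\rho(e,Y)$ with $Y$ at distance at most $ir$ from $H(\xi)$. The closed ball of radius $(i+1)r$ about a point of $H(\xi)$ is contractible, and its image lies between $F_i(\xi)$ and $F_{i+1}(\xi)$. So $F_i(\xi)$ is inessential in $F_{i+1}(\xi)$.

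\medskip\noindent{\em Step 2: Control.}
Let $\cB$ be the set of pairs $(x,\hat\rho)$ with $\hat\rho\in F_{n_0+1}(\xi)$, for all choices of $x$, $e$ and non-ideal $\xi$. We verify the conditions of Lemma \ref{criterion} for $\cB$.

Let $(x_n,\hat\rho_n)\in\cB$ arise from $\xi_n=(\rho_n,z_n,t_n)$. Pass to a subsequence so that $\rho_n\to\rho$ and $(x_n,\rho_n)\in\cA$ satisfies the conditions of that lemma. Condition (a) says that the Gromov products of $\pi_S(\nu^+(\rho_n))$ and $\pi_S(\nu^-(\rho_n))$ are bounded. The points $\pi_S(b^\pm(x_n))$ stay in a bounded set, so Lemma \ref{backtrack}(2) and Theorem \ref{rafi}(4) give (a) for $\hat\rho_n$.

Suppose that $\gamma$ lies on $S^\pm$ and that $\mm_\gamma(\nu(\hat\rho_n),b(x_n))$ is unbounded. By \eqref{truncated} and Theorem \ref{rafi}(4), so is $L_\gamma(x_n,\rho_n)$. Along a subsequence, there are therefore $\rho_n'\in\cA(x_n)$ with $\rho_n'\to\rho$ and $\mm_\gamma(\nu(\rho_n'),b(x_n))\to\infty$. By Lemma \ref{criterion}, $\gamma$ is not active, and by Corollary \ref{limits}(1), $\gamma\subset e^\pm(\rho)$. No curve lies in both $e^+(\rho)$ and $e^-(\rho)$. Thus $(x_n,\hat\rho_n)$ satisfies conditions (1) and (2), and $\cB$ is controlled.

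\medskip\noindent{\em Step 3: Ideal points.}
Let $\cA_0$ be the closure of $\cA\cup\cB$, and obtain $\cA_{i+1}$ from $\cA_i$ by the inductive hypothesis for $d-1$. These sets do not depend on $x$ or $e$. Fix $x$ and $e$ again, and for ideal $\xi=(\rho,z,1)$ put
$$F_i(\xi)=\cA_i(x)\cap X_{e\vee z}.$$
This set contains $\rho$ and is inessential in $F_{i+1}(\xi)$.

We claim that $F_i$ is closed in the compact set $\Xi\times(\cA_i(x)\cap X_e)$. Let $\hat\rho_n\in F_i(\xi_n)$, with $\hat\rho_n\to\hat\rho$ and $\xi_n=(\rho_n,z_n,t_n)\to\xi$. Step 1 covers the case that $\xi$ is not ideal, so let $\xi=(\rho,z,1)$ be ideal. By Corollary \ref{limits}(2), it suffices to show that $\nu(\hat\rho_n)$ degenerates along $z$ on a subsequence.

If the $\xi_n$ are ideal, this follows from Lemma \ref{degenerate}. If they are not, that lemma and \eqref{short} show that $(e,Y(\xi_n))$ degenerates along $z$. Its non-annular projections stay a bounded distance from those of $\nu(\hat\rho_n)$, which deals with the non-closed components of $z$. If $\gamma$ is a closed leaf of $z$, then $\gamma\subset e(\rho)$, so $L_\gamma(x,\rho)=\infty$ and $L_\gamma(x,\rho_n)\to\infty$. The lower bound in \eqref{truncated} and Theorem \ref{rafi}(4) give $\mm_\gamma(\nu(\hat\rho_n),b)\to\infty$. This proves the claim.

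So $F_0\subset\dots\subset F_{n_0+1}$ is a chain over $\Xi$. The fiber $F_0(\rho,z,t)$ contains $\rho$ when $t=1$ and $\rho(e,b_e)$ when $t=0$. By Lemma \ref{carrier}, the projection $R\to A$ is null-homotopic in every neighborhood of $\cA_{n_0+1}(x)\cap X_e$. By Lemma \ref{transfer}, so is $A$. We take $\cA'=\cA_{n_0+1}$. It contains $\cA_1$, so it also serves for all $e$ with $d(e)<d$.
\end{proof}

\section{Proofs of main results}

\begin{proof}[Proof of Theorem \ref{main}]
Extend the map $\theta$ of Proposition \ref{theta} to a neighborhood of $X$ in $\cX$. Since $K$ is not locally compact, we replace it by a mapping telescope. Exhaust $K$ by finite subcomplexes $K_1\subset K_2\subset\cdots$ and let
$$\widehat K=\{(x,t)\in K\times[1,\infty):x\in K_{\lfloor t\rfloor}\}.$$
The projection $q:\widehat K\to K$ is a homotopy equivalence. If $h:X\to[1,\infty)$ is proper and large enough, then $\Theta=(\theta,h)$ is a proper map $X\to\widehat K$, and $q\Theta=\theta$.

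We will show that, for each sufficiently small neighborhood $U$ of $X$, there is a map $s:\widehat K\to U$ such that
\begin{equation}\label{inverse}
s\Theta\simeq(X\hookrightarrow U)\qquad\text{and}\qquad\theta s\simeq q.
\end{equation}
This suffices. A map $f$ from $X$ to an ANR $N$ extends over some such $U$. If $f':K\to N$ satisfies $f'q\simeq fs$, then $f\simeq fs\Theta\simeq f'\theta$. Likewise, if $f_0,f_1:K\to N$ and $f_0\theta\simeq f_1\theta$ on $X$, then the same holds on some $U$. Composing with $s$ gives $f_0q\simeq f_1q$, so $f_0\simeq f_1$.

Let $(\Xi,p)$ be either $(\widehat K,q)$ or $(X,\theta)$. Call $F\subset\Xi\times X$ {\em locally controlled} if $p\times\mathrm{id}$ takes its part over each compact subset of $\Xi$ to a controlled set. Suppose that $F$ is locally controlled and has non-empty fibers. Cover $\Xi$ by a locally finite family of compact sets $J$. Apply Proposition \ref{contract} to the closure of the controlled set coming from $J$, pull the result back over $J$, and take the union. This gives a locally controlled carrier $F'\supset F$ such that $\overline{F(\xi)}$ is inessential in $F'(\xi)$ for every $\xi$. By repetition, $F$ lies in the first term of a chain of locally controlled carriers of any desired length.

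By Lemma \ref{criterion} and (P4), the graph of $y\mapsto\rho(\emptyset,b(q(y)))$ is locally controlled over $\widehat K$. We obtain a chain $F_0\subset\dots\subset F_n$ over $\widehat K$, with $n=\dim\widehat K+1$. We need two more chains.

First, $G_0(\rho)=\{\rho\}\cup F_n(\Theta(\rho))$ is a locally controlled carrier over $X$. Extend it to a sufficiently long chain and pull this back to $X\times[0,1]$. By Lemma \ref{carrier}, there is an open set $\cU_G\supset G_0$ in $X\times U$ such that any map with graph in $\cU_G$ is homotopic in $U$ to the inclusion.

Second, choose a locally bounded, upper semicontinuous function $j:\widehat K\to\mathbb N$ so that
$$E(y)=\{x\in K_{j(y)}:\|x-q(y)\|\le j(y)\}$$
contains $q(y)$ and $\theta(F_n(y))$. Then $E\subset\widehat K\times K$ is a carrier, for the same reason that closures of controlled sets are controlled. Each fiber is contractible, being star-shaped about the point with coordinates $\max\{0,q(y)(v)-j(y)\}$. By Lemma \ref{carrier} over $\widehat K\times[0,1]$, there is an open set $\cU_E\supset E$ such that any map with graph in $\cU_E$ is homotopic to $q$.

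Let $\cU$ be the set of $(y,\rho')\in\widehat K\times U$ such that $(y,\theta(\rho'))\in\cU_E$, and $(\rho,\rho')\in\cU_G$ for all $\rho\in\Theta^{-1}(y)$. It contains $F_n$, and it is open because $\Theta$ is proper. Lemma \ref{carrier} gives a map $s$ with graph in $\cU$, and this map satisfies \eqref{inverse}.
\end{proof}

Corollary \ref{cohomology} follows at once. The cellular coboundary maps of $K$ vanish, and the largest cliques in $V$ have $3g-3$ vertices.

For Theorem \ref{cellular} we need one more fact about the way $X$ lies in $\cX$.

\begin{lemma}\label{stein}
In cases (B) and (A), the set $X$ has arbitrarily small Stein neighborhoods in $\cX$.
\end{lemma}

\begin{proof}
In case (B), Deroin and Dujardin \cite{DD} proved that $X$ is polynomially convex, which implies the lemma.

In case (A) we use an estimate for commutators of conjugate elements, which goes back to J\o rgensen. If $A,B\in\mathrm{SL}(2,\mathbb C)$ have equal traces, then
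$$\tr[A,B]-2=(\tr AB-2)(2-\tr AB^{-1}).$$
If this number has modulus less than $1/25$, then $|\tr C-2|<1/5$ for one of $C=AB^{\pm1}$, and so $|\tr^2C-4|+|\tr[C,B]-2|<1$. By J\o rgensen's inequality \cite{Jorgensen}, $\langle A,B\rangle$ is then elementary or not discrete. Hence, for non-commuting conjugate elements $a,a'\in\pi_1(M)$, the regular function
$$f_{a,a'}(\rho)=\tr[\rho(a),\rho(a')]-2$$
has modulus at least $1/25$ on $AH(M)$.

Let $U$ be a small relatively compact open neighborhood of $X$, whose closure meets $AH(M)$ only in $X$. If $\rho$ lies in its frontier, there are $a_n\ne1$ with $\rho(a_n)\to1$. Fix two non-commuting elements of $\pi_1(M)$. Centralizers of non-trivial elements are abelian and malnormal. So, after passing to a subsequence, one of the two fixed elements conjugates each $a_n$ to an element $a_n'$ which does not commute with $a_n$. Then $f_{a_n,a_n'}(\rho)\to0$.

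By compactness, there are finitely many of these functions $f_i$ such that $\min_i|f_i|<1/50$ on the frontier of $U$. The set $\{\min_i|f_i|>1/50\}$ is a Stein open subset of the affine character variety. Its intersection with $U$ is open and closed in it, and contains $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cellular}]
By Proposition \ref{celllike}, $X$ is cell-like. In particular it is connected, so in case (A) the components of $AH(M)$ are $X$ and its complex conjugate.

The part of $R_\emptyset$ over $\PML(\Sigma)\cong S^{2d-1}$ projects onto both $\partial X$ and $\PML(\Sigma)$, with cell-like fibers. A surjection of finite-dimensional compacta with cell-like fibers is a shape equivalence \cite{Sher}. So $\partial X$ has the shape of $S^{2d-1}$.

McMillan's criterion (\cite{McMillan}, see \cite[\S3.2]{DV}) states that a cell-like compact set $X$ in a smooth manifold of dimension at least five is cellular, provided that each neighborhood $U$ of $X$ contains a neighborhood $U'$ such that all loops in $U'\setminus X$ are null-homotopic in $U\setminus X$. Here the dimension is $2d\ge6$. We check the condition by the Morse theory argument used for complements of polynomially convex sets in \cite{Forstneric}.

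Choose $U'$ to be null-homotopic in $U$, and let $\alpha$ be a loop in $U'\setminus X$. By Lemma \ref{stein}, $X$ has a Stein neighborhood in $U'\setminus\alpha$. Take a strictly plurisubharmonic Morse exhaustion of it, and let $\Omega$ be a compact regular sublevel set containing $X$ in its interior. All critical points have index at most $d$. Turning the handles upside down, $U$ is obtained from $U\setminus\operatorname{int}\Omega$ by attaching handles of index at least $d\ge3$, and these do not change the fundamental group. Since $\alpha$ is null-homotopic in $U$, it is null-homotopic in $U\setminus\operatorname{int}\Omega\subset U\setminus X$. Thus $X$ is cellular.

Finally, the complement of a cellular set is homeomorphic to the complement of a point \cite{Brown}. In case (B) this is $S^{6g-7}\times\mathbb R$.
\end{proof}

\end{document}
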